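\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath,enumerate}
\newcommand{\h}{\mathbb H}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\mc}{\mathcal}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Ima}{Im}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[prop]{Remark}

\begin{document}

\title[A shortage of Maass cusp forms]{A shortage of Maass cusp forms for all but countably many Fuchsian lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
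By a theorem of Selberg, the Maass cusp forms of a congruence group satisfy Weyl's law with remainder $O(T\log T)$. We show that, up to conjugation, only countably many nonuniform Fuchsian lattices have this property. Outside a countable set of lattices, the number of cusp forms falls short of Weyl's term by at least $cT(\log T)^2/\log\log T$ for all large $T$, and the poles of the scattering determinant approach the critical line. The result holds for every signature and needs no hypothesis on multiplicities. The proof combines cutting sequences of geodesics with Eisenstein series of quasi-Fuchsian groups.
\end{abstract}

\maketitle

\section{Introduction}

Whether a noncompact hyperbolic orbifold of finite area carries many Maass cusp forms is a question that goes back to Roelcke and Selberg. Symbolic dynamics offers one way to study cusp forms without arithmetic tools. Pohl \cite{Po} constructed codings of geodesics by ideal polygons for this purpose, for arithmetic and nonarithmetic groups alike. In this article we use a coding of this kind to bound the number of cusp forms from above.

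Throughout, a \textit{lattice} is a cofinite, non-cocompact discrete subgroup $\Gamma$ of $\PSL_2(\R)$. Torsion is allowed. Let $N_\Gamma(T)$ be the number of linearly independent Maass cusp forms for $\Gamma$ with eigenvalue at most $\frac14+T^2$. We call
\[
D_\Gamma(T):=\frac{\vol(\Gamma\backslash\h)}{4\pi}\,T^2-N_\Gamma(T)
\]
the \textit{deficit} of $\Gamma$.

\subsubsection*{Earlier results}
For congruence groups, Selberg \cite{Se1} proved
\begin{equation}\label{congr}
D_\Gamma(T)=O(T\log T).
\end{equation}
Phillips and Sarnak \cite{PS} found that deformations of $\Gamma$ can destroy cusp forms. Their work led to the conjecture that an abundance of cusp forms occurs only for arithmetic lattices, see \cite{Sa2}. Wolpert \cite{Wo} and Luo \cite{Lu} proved the scarcity of cusp forms for generic members of certain families, under unproven assumptions on multiplicities of eigenvalues. Hillairet and Judge \cite{HJ} showed unconditionally that a generic hyperbolic triangle with one cusp has no nonconstant Neumann eigenfunction. Such triangles do not generate discrete groups.

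These results concern generic parameters, and in a space of higher dimension they allow exceptional subvarieties. The conjecture predicts more. Since there are only countably many arithmetic lattices up to conjugation, it predicts that no curve in any Teichm\"uller space consists of lattices satisfying \eqref{congr}.

\subsubsection*{Main results}
We prove this prediction. Set
\[
\omega(T):=\frac{T(\log T)^2}{\log\log T}.
\]

\begin{thm}\label{main}
For every lattice $\Gamma$ outside a countable set of conjugacy classes there exists $c>0$ such that $D_\Gamma(T)\ge c\,\omega(T)$ for all sufficiently large $T$. In particular, only countably many conjugacy classes of lattices satisfy \eqref{congr}.
\end{thm}

For $\PSL_2(\Z)$, the nonreal poles of the scattering determinant are the nonreal zeros of $\zeta(2s)$. Their distance from the line $\Rea s=\frac12$ governs the equidistribution of long closed horocycles \cite{Za}. For any lattice, the error in this equidistribution at height $y\to0$ is $o(y^{1/2})$, once the terms from the residual spectrum are removed \cite{Sa1}. The next statement shows that even a quasi-Riemann hypothesis can hold for only countably many lattices.

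\begin{cor}\label{poles}
Let $\Gamma$ lie outside the countable set of Theorem~\ref{main}.
\begin{enumerate}[{\rm (i)}]
\item For large $T$, at least half of the poles $s$ of the scattering determinant with $\Rea s<\frac12$ and $|\Ima s|\le T$ satisfy $\frac12-\Rea s\le C\log\log T/\log T$.
\item There are a cusp and a function $f\in C_c^\infty(\Gamma\backslash\h)$ such that, for every $\delta>0$, the mean of $f$ over the closed horocycle of height $y$ is not a finite linear combination of real powers of $y$ up to $O(y^{1/2+\delta})$.
\end{enumerate}
\end{cor}

Both results rest on a theorem about deformations, in which no direction is excluded.

\begin{thm}\label{arcs}
Let $t\mapsto\Gamma_t$ be a nonconstant real-analytic arc in the Teichm\"uller space of a lattice, defined near $t=0$. There exist $c,T_0>0$ such that for each $T\ge T_0$ we have $D_{\Gamma_t}(T)\ge c\,\omega(T)$ for all sufficiently small $t\ne0$ (depending on $T$).
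\end{thm}

For example, every nonconstant analytic deformation of a congruence group immediately destroys $\gg\omega(T)$ of its cusp forms with eigenvalue at most $\frac14+T^2$.

These results do not settle the full conjecture. We do not show that $D_\Gamma(T)=o(T^2)$ holds for only countably many lattices, and we do not identify the exceptional set.

\subsubsection*{Origins of the methods}
Pseudo-Laplacians and their analytic perturbation come from \cite{LP,CdV,PS}, and the distinction between cuspidal and noncuspidal eigenvalue branches is used as in \cite{HJ}. Kim \cite{Ki} extended Laplacians holomorphically to quasi-Fuchsian groups. Christiansen \cite{Ch} used complex parameters to obtain generic lower bounds for resonances of potentials. Our geometric input is a quantitative form of Thurston's observation \cite{Th} that maximally stretched geodesics do not cross. We express it through Penner's $\lambda$-lengths \cite{Pe}. The resulting count is in the spirit of Birman and Series \cite{BS} and uses Cassaigne's formula \cite{Ca} for the complexity of a language.

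\subsubsection*{Outline of this article}
Section~\ref{sec_prelim} collects the background, and Section~\ref{sec_sketch} sketches the argument. Sections~\ref{sec_action} and \ref{sec_coding} contain its geometric part, and Sections~\ref{sec_complex} and \ref{sec_winding} its analytic part. The main results are deduced in Section~\ref{sec_proofs}.

\section{Preliminaries}\label{sec_prelim}

We write $z=x+iy$ for points of $\h$, and $e(x):=e^{2\pi ix}$. The letters $c,C$ denote positive constants which may change from line to line.

\subsection{Eisenstein series}
We refer to \cite{Iw} for the following facts. For each cusp $\fa$ of $\Gamma$ fix a scaling matrix $\sigma_\fa$, so that $\sigma_\fa^{-1}\Gamma_\fa\sigma_\fa$ is generated by $z\mapsto z+1$. Heights at $\fa$ are measured by $\Ima\sigma_\fa^{-1}z$. The horoballs of height $>1$ at distinct cuspidal points are disjoint. The Eisenstein series $E_\fa(z,s)$ has the zeroth Fourier coefficient $\delta_{\fa\fb}y^s+\Phi_{\fa\fb}(s)y^{1-s}$ at $\fb$. With $\varphi:=\det\Phi$ and
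\[
W_\Gamma(T):=-\frac1{4\pi}\int_{-T}^T\frac{\varphi'}{\varphi}\big(\tfrac12+ir\big)\,dr,
\]
Selberg's Weyl law \cite{Se1} gives
\begin{equation}\label{weyl}
D_\Gamma(T)=W_\Gamma(T)+O(T\log T).
\end{equation}
By \cite{Se2} (see also \cite{Ke}), the poles $s$ of $\varphi$ with $\Rea s<\frac12$ and $|\Ima s|\le T$, counted with multiplicity, satisfy
\begin{equation}\label{selberg}
\sum 1=2W_\Gamma(T)+O(T),\qquad \sum\big(\tfrac12-\Rea s\big)=O(T\log T).
\end{equation}

\subsection{Pseudo-Laplacians}
Let $Y\ge3$. Let $\mc H\subseteq L^2(\Gamma\backslash\h)$ consist of the functions whose zeroth Fourier coefficients vanish above height $Y$ at all cusps. The Dirichlet form, restricted to $\mc H$, defines a self-adjoint operator $A\ge0$ with compact resolvent \cite{LP,CdV}. Let $P$ be the bounded operator which assigns to a function its zeroth coefficients on $2<y<Y$. The cusp forms are exactly the eigenfunctions of $A$ in $\ker P$.

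The remaining eigenfunctions with eigenvalue $\frac14+r^2$, $r>0$, are truncated Eisenstein series, up to adding cusp forms. They occur when the unitary matrix $Y^{-2ir}\Phi(\frac12+ir)$ has the eigenvalue $-1$. By the Maass--Selberg relations its eigenvalues always pass $-1$ in the same direction, so there are $W_\Gamma(T)+O(T)$ of them with $r\le T$. With \eqref{weyl} we obtain
\begin{equation}\label{total}
\#\{\text{eigenvalues of $A$ up to $T^2$}\}=\frac{\vol(\Gamma\backslash\h)}{4\pi}T^2+O(T\log T).
\end{equation}

Near a given point, Teichm\"uller space is parametrized by representations $\rho_\xi$ of $\Gamma$ and scaling matrices $\sigma_{\fa,\xi}$ which are real-analytic in $\xi$. There are equivariant diffeomorphisms of $\h$, analytic in $\xi$, which equal $\sigma_{\fa,\xi}\sigma_\fa^{-1}$ above height $2$ at $\fa$. To obtain them, average the isometries $\rho_\xi(\gamma)\gamma^{-1}$ and $\rho_\xi(\gamma)\sigma_{\fa,\xi}\sigma_\fa^{-1}\gamma^{-1}$ in the hyperboloid model with an invariant partition of unity, and normalize.

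We pull back the metric and conjugate by the square root of the Jacobian, which is $1$ above height $2$. The pseudo-Laplacians then become operators $A_\xi$ on the fixed space $\mc H$, and $P$ does not depend on $\xi$. Their forms $Q_\xi$ have a common domain, extend holomorphically to complex $\xi$, and satisfy
\begin{equation}\label{forms}
|Q_\xi(u,v)-Q_{\xi'}(u,v)|\le C|\xi-\xi'|\,\|u\|_{H^1}\|v\|_{H^1},
\end{equation}
with $C$ independent of $Y$.

Now consider an analytic arc with parameter $t$ in an interval $I\ni0$. By \cite[VII, Theorem~3.9 and Remark~4.22]{Ka} there are distinct analytic functions $\lambda_j$ on $I$ and analytic orthogonal projections $\Pi_j$ of finite rank such that $\sum_j\Pi_j(t)=1$ and $A_t=\sum_j\lambda_j(t)\Pi_j(t)$. From \eqref{forms} we get $|\lambda_j'|\le C(1+\lambda_j)$. We shrink $I$, independently of $Y$, so that
\begin{equation}\label{branches}
1+\lambda_j(t)\ge\tfrac12\big(1+\lambda_j(0)\big)\qquad\text{for all $j$ and $t\in I$.}
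\end{equation}

\begin{defi}
The branch $\lambda_j$ is called \textit{visible} if $P\Pi_j$ does not vanish identically on $I$. We let $\nu(\Lambda)$ be the number of visible branches with $\lambda_j(0)\le\Lambda$.
\end{defi}

\subsection{Further known results}
We will use the following theorems.
\begin{enumerate}[{\rm (K1)}]
\item A homomorphism $\Gamma\to\PSL_2(\C)$ which is sufficiently close to the inclusion and maps parabolic elements to parabolic elements is injective with discrete image \cite{Be,Ma}.
\item If a discrete subgroup of $\PSL_2(\C)$ contains $z\mapsto z+1$, then every nonzero lower left entry of its elements has modulus at least $1$ (Shimizu--Leutbecher).
\item If $f$ is holomorphic on the unit disc and omits $0$ and $1$, then $|f'(0)|\le C|f(0)|\big(1+\big|\log|f(0)|\big|\big)$ (Landau's theorem, see \cite{He}).
\item Every nonzero tangent vector to the Teichm\"uller space of a hyperbolic surface of finite area lengthens some closed geodesic to first order \cite[Theorem~5.1]{Th}. By passing to a torsion-free subgroup of finite index, the same holds for every lattice.
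\end{enumerate}

\section{A sketch of the proof}\label{sec_sketch}

The core of the article is the bound $\nu(T^2)\gg\omega(T)$ for every nonconstant arc. To prove it at frequency $R$, we give the deformation parameter the small imaginary part $R^{-1/2}$.

\subsection*{Few poles permit little winding}
Suppose that there are only $N$ visible branches up to frequency about $R$. We show that a suitably normalized Eisenstein series has only $O(N)$ poles in this range at the complex parameter as well. By Jensen's formula, the argument of a combination of its Fourier coefficients then varies by $O(N)$ along a segment of length about $R$.

\subsection*{A combination with much winding}
The Fourier coefficients are Dirichlet series over geodesics between cusps. At the complex parameter the lengths are complex, and the series converge only in a sector. Near the edge of this sector, a geodesic contributes only if the deformation stretches it at almost the maximal rate. Such geodesics can hardly cross each other, so they have few cutting sequences. Up to length $M\asymp(\log R)^2/\log\log R$ their number is a small power of $R$.

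By interpolation we find a combination of Fourier coefficients in which all of them cancel, except for one of length about $M$. The argument of this combination varies by $\gg RM$. Hence $N\gg RM$.

\section{The action of geodesics between cusps}\label{sec_action}

In Sections~\ref{sec_action}--\ref{sec_winding} we fix a nonconstant arc as above and a point $t_1\in I$ at which its derivative is nonzero. We set $\Gamma:=\Gamma_{t_1}$ and $t=t_1+r\theta$ with a small $r>0$. The representations $\rho_\theta$ of $\Gamma$ and the scaling matrices $\sigma_{\fa,\theta}$ are then holomorphic for $|\theta|<1$, and (K1) applies there. After conjugation, $\infty$ is a cusp with $\sigma_{\infty,\theta}=1$. Constants may depend on these data. A dot denotes the derivative at $\theta=0$.

\subsection{Complex lengths}
Let $\mc C$ be the set of cuspidal points of $\Gamma$, and let $\mc O:=\Gamma\infty$. To $v=\gamma\fa\in\mc C$ we attach the first column of $\rho_\theta(\gamma)\sigma_{\fa,\theta}$, which is well defined up to sign, and the corresponding point $v_\theta\in\C\cup\{\infty\}$. For $v\ne w$ let $c_\theta(v,w)$ be the determinant of the two columns, with the sign chosen such that $c(v,w):=c_0(v,w)>0$.

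After $v$ is moved to $\infty$, the generator of the stabilizer of $w$ has the lower left entry $\pm c_\theta(v,w)^2$. This entry is nonzero, since the two stabilizers do not commute. So (K1) and (K2) give $|c_\theta(v,w)|\ge1$. Hence
\[
\ell_\theta(v,w):=2\log c_\theta(v,w)
\]
is holomorphic with nonnegative real part, and it is real for real $\theta$. Its value $\ell(v,w)$ at $0$ is the distance between the horoballs of height $1$ at $v$ and $w$. The inequalities of Carath\'eodory and Harnack give, for $|\theta|\le\frac12$,
\begin{equation}\label{taylor}
\ell_\theta=\ell+\dot\ell\,\theta+\ell_2\,\theta^2+O(\ell|\theta|^3),\qquad |\dot\ell|,|\ell_2|\le2\ell,\qquad \Rea\ell_\theta\ge\ell/3,
\end{equation}
with real $\dot\ell$ and $\ell_2$. All these quantities are symmetric and $\Gamma$-invariant. We omit the second argument when it is $\infty$.

If $v,w\in\mc C\cap\R$ and $0<|v-w|\le\frac12$, then $v_\theta-w_\theta$ omits $0$ and $1$. Applying (K3) on discs of radius $\frac12$ and integrating, we obtain
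\begin{equation}\label{motion}
\Big|\log\frac{v_\theta-w_\theta}{v-w}\Big|\le C|\theta|\log\frac1{|v-w|}\qquad\text{for $|\theta|\le\tfrac12$.}
\end{equation}
Since $(v+1)_\theta=v_\theta+1$, it follows that $\Ima v_\theta$ and $\dot v$ are bounded uniformly in $v$. The same statements hold at every cusp.

For distinct $v,p,w\in\mc C$ set
\[
d=d_p(v,w):=\frac{c(v,w)}{c(v,p)\,c(p,w)}.
\]
This is the Euclidean distance of $v$ and $w$ in the coordinate at $p$. So the geodesic $(v,w)$ rises to height $d/2$ at $p$. We have
\begin{equation}\label{three}
\begin{aligned}
\ell(v,w)&=\ell(v,p)+\ell(p,w)+2\log d,\\
\dot\ell(v,w)&=\dot\ell(v,p)+\dot\ell(p,w)+2\dot d/d,\qquad |\dot d|\le C.
\end{aligned}
\end{equation}
Given two pairs $(v,p)$ and $(p,w)$, we can choose $w'\in\Gamma_pw$ with $1\le d_p(v,w')\le2$. We say that $(v,w')$ arises by \textit{gluing}. By \eqref{three}, $\ell$ and $\dot\ell$ are additive under gluing up to bounded errors.

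\subsection{Nearly optimal geodesics}

\begin{defi}
The \textit{maximal stretch rate} and the \textit{action} are
\[
\kappa:=\limsup_{\ell(v,w)\to\infty}\frac{\dot\ell(v,w)}{\ell(v,w)},\qquad \alpha(v,w):=\kappa\,\ell(v,w)-\dot\ell(v,w).
\]
\end{defi}

\begin{lemma}\label{below}
We have $0<\kappa\le2$, and $\alpha(v,w)\ge-C$ for all pairs. If $\alpha(v,w)$ is bounded above, then so is $d_p(v,w)$, uniformly in $p\ne v,w$.
\end{lemma}

\begin{proof}
By (K4), some hyperbolic $\gamma\in\Gamma$ is lengthened to first order. The functions $\ell_\theta(v,\gamma^nv)/n$ converge near $\theta=0$ uniformly to the complex translation length of $\rho_\theta(\gamma)$. Hence $\kappa>0$, and \eqref{taylor} gives $\kappa\le2$.

Start with any pair, glue it to its reverse, and iterate. The actions and lengths of the resulting pairs satisfy $\alpha^{(k+1)}\le2\alpha^{(k)}+C_0$ and $\ell^{(k+1)}\le2\ell^{(k)}+2$. Suppose that $\alpha^{(0)}<-C_0$. Then $\alpha^{(k)}\le2^k(\alpha^{(0)}+C_0)$ and $\ell^{(k)}\le2^k(\ell^{(0)}+2)$. So $\ell^{(k)}\to\infty$ while $\alpha^{(k)}/\ell^{(k)}$ stays below a negative constant. This contradicts the definition of $\kappa$.

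Finally, \eqref{three} now gives $\alpha(v,w)\ge2\kappa\log d_p(v,w)-C$ whenever $d_p(v,w)\ge1$.
\end{proof}

\begin{prop}\label{optimal}
Let $L$ be large, $\eps:=e^{-L}$ and $L\le M\le L^2$. There exists $v^*\in\mc O\cap\R$ with $|\ell(v^*)-M|\le C$ and $\alpha(v^*)\le C$ such that
\[
\alpha(v)\ge\alpha(v^*)-\eps^2\qquad\text{for all $v\in\mc O$ with $|v-v^*|\le2\eps^4$.}
\]
\end{prop}

\begin{proof}
Set $\delta:=\eps^3/M$. By the definition of $\kappa$ and one gluing, there is a pair in $\mc O\times\mc C$ of arbitrarily large length $M'$ and of action at most $\delta M'/2$. On the pairs in $\mc O\times\mc C$ consider
\[
J:=\alpha-\delta\min(\ell,M').
\]
Its infimum is finite and at most $-\delta M'/2$. Choose $(v^*,w)$ with $J(v^*,w)\le\inf J+\eps^3$. Since $\alpha\ge-C$, we have $\ell(v^*,w)\ge2M$ if $M'$ is large enough.

Suppose that $d=d_p(v^*,w)\ge2$ for some $p$. Replacing $(v^*,w)$ by the pair glued from $(v^*,p)$ and $(p,w)$ lowers $J$ by at least $2(\kappa-\delta)\log d-C$. Therefore $d\le C$. So the part of $(v^*,w)$ between the horoballs at its ends stays in a fixed set which is compact modulo $\Gamma$.

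Let $z$ be the point on this part at distance $M$ from the horoball at $v^*$. Translate $z$ into a fixed compact set. Among three fixed points of $\mc O$, one has spherical distance at least $c$ from both $v^*$ and $w$. Move it to $\infty$ by one of three fixed elements of $\Gamma$. Then
\[
|v^*|,|w|\le C,\qquad |v^*-w|\ge c,\qquad \ell(v^*)=M+O(1).
\]

Let $v\in\mc O\cap\R$ with $|v-w|\asymp1$. By \eqref{three} with $p=\infty$ we have $\ell(v,w)\ge\ell(v^*,w)-2M$. The choice of $(v^*,w)$ therefore gives
\[
\alpha(v,w)\ge\alpha(v^*,w)-3\eps^3.
\]
If $v$ is a suitable integer translate of a fixed point of $\mc O$, then this and \eqref{three} yield $\alpha(v^*)\le C$. If $|v-v^*|\le2\eps^4$, then \eqref{motion} and \eqref{three} yield
\[
\alpha(v,w)-\alpha(v^*,w)=\alpha(v)-\alpha(v^*)+O(L\eps^4).
\]
This proves the last assertion.
\end{proof}

\section{Cutting sequences of nearly optimal geodesics}\label{sec_coding}

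We keep $L$, $\eps$, $M$ and $v^*$ from Proposition~\ref{optimal}. In this section we bound the size of
\[
\mc K:=\big\{v\in\mc O\ \big|\ |v-v^*|\le\eps^4,\ \ell(v)\le3M,\ \alpha(v)\le\alpha(v^*)+\eps\big\}.
\]

Fix a torsion-free subgroup $\Gamma'$ of finite index in $\Gamma$ and a $\Gamma'$-invariant ideal triangulation of $\h$ with vertex set $\mc C$. The \textit{cutting sequence} of an oriented geodesic between two points of $\mc C$ is the finite sequence of edges it crosses, each with the direction of crossing. A \textit{block} is a sequence of consecutive terms of a cutting sequence. Every block can be continued in exactly two ways at each end.

Consider a geodesic of action at most a fixed constant $C_1$. By Lemma~\ref{below}, all its crossings take place in a fixed set $\h_0$, the complement of sufficiently small horoballs. It follows that it crosses at most $C$ edges with a common vertex, and that a segment of length $l$ on it crosses at most $C(l+1)$ edges. Its whole cutting sequence has at most $C(\ell+1)$ terms.

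\begin{lemma}\label{exchange}
There is $k_0$, depending on $C_1$, with the following property. Let $(w_1,v_1)$ and $(w_2,v_2)$ be oriented geodesics of action at most $C_1$ which cross each other. Suppose that their cutting sequences share a block of $k\ge k_0$ edges and continue it in different ways at both ends. Then
\[
\alpha(w_1,v_2)+\alpha(w_2,v_1)\le\alpha(w_1,v_1)+\alpha(w_2,v_2)-e^{-Ck}.
\]
\end{lemma}

\begin{proof}
Set
\[
U:=\frac{c(w_1,v_2)\,c(w_2,v_1)}{c(w_1,v_1)\,c(w_2,v_2)},\qquad V:=\frac{c(v_1,v_2)\,c(w_1,w_2)}{c(w_1,v_1)\,c(w_2,v_2)}.
\]
Ptolemy's relation $U+V=1$ holds for all $\theta$, so $\dot U+\dot V=0$. With $\Sigma:=\alpha(w_1,v_1)+\alpha(w_2,v_2)$ we have
\begin{align*}
\beta_U&:=\alpha(w_1,v_2)+\alpha(w_2,v_1)-\Sigma=2\kappa\log U-2\dot U/U,\\
\beta_V&:=\alpha(v_1,v_2)+\alpha(w_1,w_2)-\Sigma=2\kappa\log V-2\dot V/V.
\end{align*}
Hence
\[
U\beta_U+V\beta_V=2\kappa(U\log U+V\log V)\le-2\kappa V\log(1/V).
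\]
Lemma~\ref{below} gives $\beta_V\ge-C$. So $\beta_U\le-V$ as soon as $V$ is below a fixed constant.

We have $V=\sin^2(\vartheta/2)$, where $\vartheta$ is the angle between the two oriented geodesics. Each edge meets $\h_0$ in a set of bounded diameter. Thus, between the first and the last edge of the block, the geodesics run in the same direction at bounded distance for a length of at least $ck-C$. Therefore $V$ is as small as required if $k_0$ is large.

It remains to show $V\ge e^{-Ck}$. Let $p$ be the new vertex of the triangle which follows the block. It lies between $v_1$ and $v_2$. The $i$-th geodesic goes on to cross at most $C$ edges at $p$. Let $(p,p_i)$ be the next edge at $p$. Then $p_i$ lies between $p$ and $v_i$, possibly with $p_i=v_i$. Define $q_1,q_2$ in the same way at the other end. The cross-ratio $V$ decreases when the arcs $[v_1,v_2]$ and $[w_1,w_2]$ shrink to $[p_1,p_2]$ and $[q_1,q_2]$. Since all determinants $c(\cdot,\cdot)$ are at least $1$, we get
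\[
V\ge c(q_1,p_1)^{-1}c(q_2,p_2)^{-1}.
\]
The geodesic $(q_i,p_i)$ crosses at most $k+C$ edges. By Ptolemy's relation, the maximum of $c(q_i,\cdot)$ over the vertices of a triangle grows at most by a constant factor from one triangle to the next. So $c(q_i,p_i)\le e^{Ck}$.
\end{proof}

\begin{prop}\label{count}
We have $\#\mc K\le\eps^{-1}L^{C_2M/L}$, where $C_2\ge1$ does not depend on $L$ and $M$.
\end{prop}

\begin{proof}
For $v\in\mc K$, the cutting sequence of $(\infty,v)$ consists of at most $CM$ nested semicircles. It determines $v$, apart from boundedly many $v$ for which it is empty. We split it into its \textit{head}, formed by the semicircles of Euclidean diameter greater than $\eps^4$, and the remaining \textit{tail}. The last edge of a head lies above one of the three points $v^*$ and $v^*\pm\eps^4$. So there are at most $CM$ heads.

Let $k_1:=\lfloor c_1L\rfloor$ with a small $c_1>0$. Let $\mc W_k$ be the set of $\Gamma'$-orbits of blocks of $k$ edges which occur in a tail with at least $k_1+2$ edges. For $B\in\mc W_k$, let $l(B)$ and $r(B)$ be the numbers of its left and right continuations in $\mc W_{k+1}$. Let $b(B)$ be the number of its two-sided continuations in $\mc W_{k+2}$.

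We claim that $b(B)\le3$ if $k_0\le k\le k_1$. Otherwise there are $v_1,v_2\in\mc K$ and $\gamma\in\Gamma'$ such that $(\infty,v_1)$ and $(\gamma\infty,\gamma v_2)$ share a block representing $B$, continue it in different ways at both ends, and cross each other. The block comes from the tails of both $v_1$ and $v_2$. Hence
\[
|\gamma v_2-v_1|\le\eps^4\qquad\text{and}\qquad|\gamma^{-1}v_1-v_2|\le\eps^4.
\]
Proposition~\ref{optimal} and Lemma~\ref{exchange} now give
\[
2\alpha(v^*)-2\eps^2\le\alpha(\gamma v_2)+\alpha(\gamma^{-1}v_1)\le2\alpha(v^*)+2\eps-e^{-Ck}.
\]
This is impossible if $c_1$ is small, and the claim follows.

Since $\Gamma'$ acts freely on blocks, we have
\[
\#\mc W_{k+2}-2\,\#\mc W_{k+1}+\#\mc W_k=\sum_{B\in\mc W_k}\big(b(B)-l(B)-r(B)+1\big).
\]
For $k_0\le k\le k_1$ each summand is nonpositive, because $l,r\le2$, $l+r\ge1$ and $b\le\min(3,lr)$. So $\#\mc W_k$ is concave in this range, and $\#\mc W_{k_1}\le CL$.

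A tail with at least $k_1+2$ edges is covered by $O(M/L)$ overlapping blocks of $k_1$ edges. It is determined by its first edge, its length and the orbits of these blocks. For a given head there are thus at most $L^{CM/L}$ such tails. The number of shorter tails is $O(2^{k_1})$, which is at most $\eps^{-1}$.
\end{proof}

\section{Poles at a complex parameter}\label{sec_complex}

Let $R$ be a large integer, and set
\[
\theta_R:=iR^{-1/2},\qquad N:=R+\nu(100R^2).
\]
In this section constants may also depend on $Y$. We write $A(\theta)$ for the pseudo-Laplacian at the parameter $\theta$, and $\mu:=\lambda+1$ for the shifted spectral variable.

By \eqref{forms} and the choice of a small $r$ we have
\[
A(\theta)+1=(A(0)+1)^{1/2}(1+T_\theta)(A(0)+1)^{1/2},\qquad\|T_\theta\|\le|\theta|/2.
\]
So the numerical range of $A(\theta)+1$ lies in the sector $|\arg\mu|\le|\theta|$. Outside this sector the resolvent is bounded by the inverse distance to it. By \eqref{total}, the $j$-th singular value of $K_\theta:=(A(\theta)+1)^{-1}$ is $O(1/j)$. Weyl's inequality then shows that the eigenvalues of $A(\theta)+1$, listed with algebraic multiplicity, satisfy
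\begin{equation}\label{eigen}
|\mu_j|\ge cj.
\end{equation}

Fix a smooth function $\chi$ on $[2,Y]$ which is $0$ near $2$ and $1$ near $Y$. We regard $\chi$ and $\Delta\chi=-y^2\chi''$ as functions of the height at the cusp $\infty$, extended by zero to $\Gamma\backslash\h$. Define
\[
u(\lambda,\theta):=\chi+(A(\theta)-\lambda)^{-1}(\lambda\chi-\Delta\chi)\in\mc H.
\]
The function $\lambda\chi-\Delta\chi$ is orthogonal to $\ker P$. So for real $\theta$ the poles of $u(\cdot,\theta)$ are simple and lie on visible branches. By \eqref{branches}, at most $N$ of them have $\mu\le40R^2$.

\begin{prop}\label{few}
There is a polynomial $B(\lambda)$ of degree at most $CN$, monic in the variable $\lambda/R^2$, such that $B(\lambda)u(\lambda,\theta_R)$ is holomorphic and of norm at most $e^{CN}$ on $|\mu|\le4R^2$.
\end{prop}

\begin{proof}
Let $d(\mu,\theta):=\det_2(1-\mu K_\theta)$ be the regularized determinant. Then $d(0,\theta)=1$, and $d$ and $du$ are holomorphic. By Carleman's inequalities \cite[XI.6]{DS}, both are bounded by $e^{C(1+|\mu|^2)}$.

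We first count the poles. The germs of holomorphic functions in $(\mu,\theta)$ form a factorial ring. So there is a smallest divisor $\mc P$ whose local equations $h$ make $hu$ holomorphic. It is bounded by the divisor of $d$. In particular, its slice $\mc P_\theta$ at any $\theta$ is discrete and satisfies \eqref{eigen}. The slice bounds the poles of $u(\cdot,\theta)$ with their orders.

Outside a discrete set of points, $\mc P$ has a local equation $h=(\mu-\mu_1(\theta))^k$, and $hu$ does not vanish on $\mc P$. Hence $\mc P_\theta$ equals the polar divisor of $u(\cdot,\theta)$ for all but countably many $\theta$.

With $q:=\lceil\log R\rceil$ define
\[
G(\theta):=\sum_{\mu\in\mc P_\theta}\exp\Big(-\Big(\frac{\mu}{20R^2}\Big)^q\Big)\qquad\text{for $|\theta|\le R^{-1/4}$.}
\]
The $q$-th powers have arguments $o(1)$. By \eqref{eigen} the series converges uniformly, and $|G|\le CR^2$. Its partial sums over discs whose boundaries avoid $\mc P_\theta$ are locally holomorphic in $\theta$, by the argument principle. Thus $G$ is holomorphic.

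For real $\theta$, the terms with $\mu>40R^2$ contribute at most $1$. So $|G|\le N+1$ at all but countably many real $\theta$, and then at all real $\theta$. In the upper half-disc, the circular arc has harmonic measure $O(R^{-1/4})$ at $\theta_R$. The two-constants theorem gives $|G(\theta_R)|\le2N$.

At $\theta_R$, each term with $|\mu|\le20R^2$ has real part at least $\frac13$. Each term with $|\mu/20R^2|^q\le R^{1/4}$ has positive real part, since its argument is at most $qR^{-1/4}$ in modulus. The remaining terms contribute at most $1$ in total. Therefore $\mc P_{\theta_R}$ has at most $CN$ points in $|\mu|\le20R^2$. Let $B$ be the product of the factors $(\mu-\mu_j)/R^2$ over these points. On this disc, $Bu$ is holomorphic and $|B|\le e^{CN}$.

It remains to bound $Bu$. By the minimum modulus theorem there is a circle about $0$, of radius between $10R^2$ and $20R^2$, on which $|d|\ge e^{-CR^4}$. So $\|Bu\|\le e^{CR^4}$ on $|\mu|\le10R^2$. If in addition $|\Ima\mu|\ge R^{7/4}$, then the resolvent bound gives $\|Bu\|\le e^{CN}$. Finally consider the rectangle $|\Rea\mu|\le9R^2$, $|\Ima\mu|\le R^{7/4}$. At points with $|\Rea\mu|\le4R^2$, its short sides have harmonic measure at most $e^{-cR^{1/4}}$. Since $\log\|Bu\|$ is subharmonic, the bound $e^{CN}$ holds at these points as well.
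\end{proof}

\section{An Eisenstein series with large winding}\label{sec_winding}

We keep $R$, $\theta_R$ and $N$, and apply Propositions~\ref{optimal} and \ref{count} with
\[
\eps:=R^{-1/20},\qquad L=\tfrac1{20}\log R,\qquad M:=\frac{L^2}{C_2\log L}.
\]
Then $\#\mc K\le R^{1/10}$. We abbreviate $\tilde v:=v_{\theta_R}$ and $\tilde\ell:=\ell_{\theta_R}$.

\subsection{The test function}
Define
\[
\Psi(x):=\cos^{2R}\big(\pi(x-\tilde v^*)\big)\prod_{v\in\mc K\setminus\{v^*\}}\frac{e(x-\tilde v)-1}{e(\tilde v^*-\tilde v)-1}=\sum_{|k|\le2R}\psi_k\,e(-kx).
\]
It equals $1$ at $\tilde v^*$ and vanishes at $\tilde v$ for all other $v\in\mc K$.

\begin{lemma}\label{test}
We have $\sum_k|\psi_k|\le e^{CR}$. If $v\in\mc C$ and $|v-v^*|\le\frac12$, then
\[
|\Psi(\tilde v)|\le\exp\big(R^{1/4}-R|v-v^*|^2\big).
\]
\end{lemma}

\begin{proof}
For $v\in\mc K\setminus\{v^*\}$, the difference $\tilde v^*-\tilde v$ is small by \eqref{motion}. On the other hand,
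\[
|\tilde v^*-\tilde v|=|c_{\theta_R}(v,v^*)|\exp\big(-\tfrac12\Rea(\tilde\ell(v)+\tilde\ell(v^*))\big)\ge e^{-3M}.
\]
All points $\tilde v$ have bounded imaginary parts. So the product in the definition of $\Psi$ is at most $e^{4M\#\mc K}\le e^{R^{1/5}}$ at each of them. The bound on the coefficients follows in the same way.

Let $Z:=\tilde v-\tilde v^*$. If $|v-v^*|\ge R^{-2}$, then $Z=(v-v^*)(1+o(1))$ by \eqref{motion}. Hence
\[
|\cos\pi Z|^2=1-\sin^2(\pi\Rea Z)+\sinh^2(\pi\Ima Z)\le1-|v-v^*|^2.
\]
Otherwise \eqref{motion} gives $|Z|\le R^{-1}$. In both cases $|\cos\pi Z|^{2R}\le2e^{-R|v-v^*|^2}$.
\end{proof}

\subsection{Fourier coefficients as Dirichlet series}
Let $g(s)$ be the meromorphic continuation of $\int_\R(1+x^2)^{-s}dx$, a quotient of Gamma functions. On the disc
\[
\mc D:=\{s\in\C\mid|s-iR|\le R/2\}
\]
it is holomorphic with $|g|\asymp R^{-1/2}$. For $k\in\Z$ set
\[
I_k(y,s):=y^s\sum_{j\ge0}\frac{(\pi ky)^{2j}}{j!\,(s+\frac12)_j}.
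\]
For $k\ne0$ this is a multiple of $\sqrt y\,I_{s-1/2}(2\pi|k|y)$.

Let $\theta$ be real and $\Rea s>1$, and let $f_k(y)$ be the $k$-th Fourier coefficient of $E_\fa$ at $\infty$. The Fourier expansion of Eisenstein series \cite[Chapter~3]{Iw} and the Wronskian of the Bessel functions give
\begin{align}
\frac{f_kI_k'-f_k'I_k}{(2s-1)g(s)}&=\sum_{v\in(\Gamma\fa\cap\R)/\Z}e(-kv_\theta)\,e^{-s\ell_\theta(v)},\label{wronski}\\
\Phi_{\fa\fb}(s)&=g(s)\sum_{v\in\Gamma_\fb\backslash(\Gamma\fa\setminus\{\fb\})}e^{-s\ell_\theta(v,\fb)}.\label{scatter}
\end{align}
We use \eqref{scatter} as the definition of $\Phi$ for complex $\theta$.

Fix $\eta\in C_c^\infty(2,3)$ with integral $1$. For $f\in\mc H$ with Fourier coefficients $f_k$ at $\infty$ define
\[
\mc L_s(f):=\frac{Y^s}{(2s-1)g(s)}\sum_{|k|\le2R}\psi_k\int f_k\,\big(2\eta I_k'+\eta'I_k\big)\,dy.
\]
The integral is the average of $f_kI_k'-f_k'I_k$ against $\eta$, after an integration by parts. On $\mc D$ we have $|(s+\frac12)_j|\ge(R/2)^j$. So $\mc L_s$ is holomorphic there with $\|\mc L_s\|\le e^{CR}$. Set
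\[
F(s):=\mc L_s\big(u(s(1-s),\theta_R)\big).
\]

\begin{lemma}\label{series}
Let $\theta=\theta_R$. In the interior of the set where all series \eqref{scatter} converge absolutely, we have the identity of meromorphic functions
\[
F(s)=\sum_\fa\big[(1+Y^{1-2s}\Phi(s))^{-1}\big]_{\infty\fa}F_\fa(s),\qquad F_\fa(s):=\sum_{v\in(\Gamma\fa\cap\R)/\Z}\Psi(v_\theta)\,e^{-s\ell_\theta(v)}.
\]
\end{lemma}

\begin{proof}
Keep $\Psi$ fixed, and first let $\theta$ be real and $s$ real and large. The function
\[
Y^{-s}\sum_\fa\big[(1+Y^{1-2s}\Phi(s))^{-1}\big]_{\infty\fa}E_\fa(\cdot,s)
\]
has the zeroth coefficient $\delta_{\infty\fb}$ at height $Y$ at the cusp $\fb$. Truncate it above $Y$, transport it to $\mc H$ and subtract $\chi$. The result lies in the form domain and solves the equation which defines $u-\chi$. Since $s(1-s)$ is not in the spectrum, it equals $u-\chi$. Now \eqref{wronski} gives the identity with $\theta$ in place of $\theta_R$.

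By \eqref{taylor} and \eqref{motion}, both sides are holomorphic in $|\theta|<\frac12$ for such $s$. So the identity holds at $\theta_R$. The interior of the set of absolute convergence is convex and contains all large real $s$. Analytic continuation in $s$ completes the proof.
\end{proof}

\subsection{The dominant term}
Let $R^{2/5}\le\sigma\le R^{2/5}+1$ and consider the segment
\[
S:=\big\{\sigma+\kappa R^{-1/2}\tau+i\tau\ \big|\ |\tau-R|\le R/10\big\}.
\]

\begin{lemma}\label{dominant}
There is a choice of $Y$, independent of $R$, such that
\[
F(s)=e^{-s\tilde\ell(v^*)}(1+o(1))\qquad\text{and}\qquad|F(s)|\ge e^{-CR^{1/2}}
\]
uniformly on $S$ as $R\to\infty$.
\end{lemma}

\begin{proof}
For $s\in S$ and every pair of cuspidal points, \eqref{taylor} gives
\begin{equation}\label{size}
\Rea(s\tilde\ell)=\sigma\ell+\tau R^{-1/2}\alpha+O(R^{-1/2}\ell).
\end{equation}
Recall that $\alpha\ge-C$, and that the sums of $e^{-2\ell}$ over the index sets in \eqref{scatter} are finite. So the series converge absolutely near $S$. With Lemma~\ref{test} we obtain on $S$
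\[
\|\Phi(s)\|,\quad|F_\fa(s)|,\quad\big|e^{s\tilde\ell(v^*)}\big|\ \le\ e^{C_3R^{1/2}},
\]
where $C_3$ does not depend on $Y$. Moreover $|Y^{1-2s}|\le Y^{-\kappa R^{1/2}}$. We fix $Y$ with $\kappa\log Y\ge4C_3$. Then Lemma~\ref{series} shows
\[
F(s)=F_\infty(s)+o\big(|e^{-s\tilde\ell(v^*)}|\big).
\]

We represent the terms of $F_\infty$ by points $v\in\mc O$ with $|v-v^*|\le\frac12$. The term of $v^*$ is $e^{-s\tilde\ell(v^*)}$, and the other terms from $\mc K$ vanish. By Lemma~\ref{test} and \eqref{size}, the quotient of the term of $v$ by that of $v^*$ has modulus at most $e^{-2\ell(v)}e^{X}$, where
\[
X:=R^{1/4}-R|v-v^*|^2+(\sigma+1)\ell(v^*)-(\sigma-3)\ell(v)-\tau R^{-1/2}\big(\alpha(v)-\alpha(v^*)\big).
\]
Note that $(\sigma+1)\ell(v^*)\le2R^{2/5}M$. If $v\notin\mc K$, then one of three cases occurs.
\begin{enumerate}[{\rm (a)}]
\item $|v-v^*|>\eps^4$. Then $X\le-R^{3/5}+CR^{1/2}$.
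\item $\alpha(v)>\alpha(v^*)+\eps$. Then $X\le-\frac12R^{9/20}$.
\item $|v-v^*|\le\eps^4$ and $\ell(v)>3M$. Then $\alpha(v)\ge\alpha(v^*)-\eps^2$ by Proposition~\ref{optimal}, and $X\le3R^{2/5}-\frac12R^{2/5}M$.
\end{enumerate}
In each case $X\le-R^{2/5}$ for large $R$. Summing over $v$ proves the lemma.
\end{proof}

\begin{prop}\label{visible}
For this choice of $Y$ we have $\nu(T^2)\ge c\,\omega(T)$ for all large $T$.
\end{prop}

\begin{proof}
Let $B$ be as in Proposition~\ref{few}, and set $p(s):=B(s(1-s))$ and $f:=pF$. Then $f$ is holomorphic on $\mc D$ with $|f|\le e^{CN}$. Choose $\sigma$ such that $p$ has no zero on $S$.

Up to sign, $p$ is monic in $s/R$, and its degree is at most $CN$. So the argument of $p$ changes by at most $CN$ along $S$. Moreover, Chebyshev's bound for monic polynomials gives a point $s_1\in S$ with $|p(s_1)|\ge e^{-CN}$. By Lemma~\ref{dominant}, also $|f(s_1)|\ge e^{-CN}$.

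Multiply $f$ by a constant of modulus $1$ such that $f(s_1)>0$. Let $s^\dagger$ be the reflection of $s$ in the line through $S$. The function $f(s)+\overline{f(s^\dagger)}$ is holomorphic on $|s-s_1|\le3R/8$ and equals $2\Rea f$ on $S$. The segment $S$ lies in $|s-s_1|\le R/4$. By Jensen's formula, $\Rea f$ has at most $CN$ zeros on $S$. Hence the argument of $f$ changes by at most $CN$ along $S$, and so does the argument of $F$.

By Lemma~\ref{dominant}, the argument of $F$ changes by $(\frac15+o(1))RM$ along $S$. Therefore
\[
RM\le C\big(R+\nu(100R^2)\big).
\]
Since $M\asymp(\log R)^2/\log\log R$, the assertion follows with $R=\lfloor T/10\rfloor$.
\end{proof}

\section{Proofs of the main results}\label{sec_proofs}

\begin{proof}[Proof of Theorem~\ref{arcs}]
Fix a large $T$. By \eqref{branches} and continuity, for small $t$ every eigenvalue of $A_t$ up to $\frac14+T^2$ lies on one of the finitely many branches with $\lambda_j(0)\le T^2+1$. By analyticity, for small $t\ne0$ these branches take distinct values, and $P\Pi_j(t)\ne0$ for the visible ones. The cusp forms thus have positive codimension in the range of each visible $\Pi_j(t)$. So
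\[
N_{\Gamma_t}(T)\le\#\{\text{eigenvalues of $A_0$ up to $T^2+1$}\}-\nu(T^2+1).
\]
Now \eqref{total} and Proposition~\ref{visible} give $D_{\Gamma_t}(T)\ge c\,\omega(T)-O(T\log T)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
There are countably many signatures, and each Teichm\"uller space is covered by countably many of the parameter domains from Section~\ref{sec_prelim}. So it suffices to work in one such domain, with $Y=3$. We write $N_\xi$ for the counting function of the lattice with parameter $\xi$.

Let $\xi_0$ be a parameter, and let $J$ be a bounded interval whose endpoints are not eigenvalues of $A_{\xi_0}$. Near $\xi_0$, the spectral subspace of $A_\xi$ for $J$ has a constant dimension $n$ and a real-analytic basis. The span of the cusp forms in it is the common kernel of $P,PA_\xi,\ldots,PA_\xi^{n-1}$. This is the kernel of a Gram matrix with real-analytic entries. So the number of cusp forms with eigenvalue in $J$ has a local maximum at $\xi_0$, and the set on which this maximum is attained is real-analytic near $\xi_0$.

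Call $T>0$ \textit{admissible} for $\xi_0$ if $T$ is rational and $\frac14+T^2$ is not an eigenvalue of $A_{\xi_0}$. For such $T$ let $Z_T$ be the germ at $\xi_0$ of $\{\xi\mid N_\xi(T)=N_{\xi_0}(T)\}$. By the previous paragraph these germs are real-analytic and decrease as $T$ grows. Since the ring of real-analytic germs is Noetherian, they are eventually equal to one germ $Z$.

Suppose first that $Z=\{\xi_0\}$. Then $\xi_0$ is an isolated point of $\{\xi\mid N_\xi(T)=m\}$ for some rational $T$ and some integer $m$. There are only countably many such points.

Suppose now that $Z\ne\{\xi_0\}$. The curve selection lemma provides a nonconstant real-analytic arc $\xi(t)$ with $\xi(0)=\xi_0$ which lies in $Z$ for small $t\ge0$. For each admissible $T$ we then have $N_{\xi(t)}(T)=N_{\xi_0}(T)$ for all small $t>0$. So Theorem~\ref{arcs} gives the asserted bound at $\xi_0$ for all large admissible $T$. These are dense and $N_{\xi_0}$ is nondecreasing, so the bound holds for all large $T$.
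\end{proof}

\begin{proof}[Proof of Corollary~\ref{poles}]
By Theorem~\ref{main}, \eqref{weyl} and \eqref{selberg}, there are at least $c\,\omega(T)$ poles with $\Rea s<\frac12$ and $|\Ima s|\le T$. Their distances from the critical line add up to $O(T\log T)$. This proves (i).

For (ii) choose $\psi\in C_c^\infty(2,\infty)$ such that $\widehat\psi(s):=\int\psi(y)y^{s-2}dy$ has no zero in $0\le\Rea s\le1$. For instance, a smooth infinite multiplicative convolution of normalized indicator functions of intervals has a Mellin transform with all zeros on one vertical line. Multiplication by a power of $y$ moves this line out of the strip.

Let $f_\fb$ be $\psi$ as a function of the height at $\fb$, and let $m_{\fa\fb}(y)$ be its mean over the closed horocycle of height $y$ at $\fa$. Unfolding the integral of $f_\fb E_\fa$ gives
\[
\int_0^\infty m_{\fa\fb}(y)\,y^{s-2}dy=\delta_{\fa\fb}\,\widehat\psi(s)+\Phi_{\fa\fb}(s)\,\widehat\psi(1-s)\qquad\text{for $\Rea s>1$.}
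\]
Suppose that every $m_{\fa\fb}$ had an expansion as in (ii). Then $\Phi$ would have only finitely many poles in some strip $\frac12-\delta<\Rea s<\frac12$. This contradicts (i).
\end{proof}

\begin{remark}
The size of $\omega$ is dictated by Proposition~\ref{count}. At frequency $R$, a crossing is penalized only if the two geodesics stay together for a length $O(\log R)$. Crossings along longer blocks cost almost nothing. So the bound on the number of nearly optimal geodesics exceeds the available degree of $\Psi$ once the length passes about $(\log R)^2$. A lower bound of order $T^2$ would require a way to treat these geodesics other than cancelling them one by one.
\end{remark}

\end{document}
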